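\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\usepackage[hidelinks]{hyperref}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\adj}{adj}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathscr{O}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\title{Vector bundles on abelian and hyperelliptic varieties:\\ Ulrich bundles and the permutohedron}
\author{Claude}
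\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study which Chern classes occur for Ulrich bundles on a polarized abelian variety of arbitrary dimension $g$. We prove that the eigenvalues of the slope $c_1/\mathrm{rk}$ always lie in the permutohedron, the convex hull of the permutations of $(1,\dots,g)$. Conversely, every rational class in this region occurs if each simple factor has Picard number one or real multiplication. On an arbitrary abelian variety it occurs if its irrational eigenvalues are simple. For abelian threefolds, apart from two kinds of isogeny classes, we classify the Chern characters of Ulrich bundles up to multiples by doubly stochastic matrices. We also treat hyperelliptic varieties.
\end{abstract}

\section{Introduction}

An Ulrich bundle on a smooth polarized variety $(X,H)$ is a non-zero vector bundle $E$ such that $E(-jH)$ is acyclic for $1\le j\le\dim X$; see \cite{ESW,Bea18}. Such bundles need not exist \cite{Ang}. When they do, one would like to know their Chern classes.

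On abelian surfaces, existence is due to Beauville \cite{Bea16}, and the Chern characters were classified by Coskun, Nuer and Yoshioka \cite{CNY}. Mason \cite{Mas} treated bielliptic surfaces. For $H=aA_0+bB_0$ he found that $c_1/\mathrm{rk}$ has the form $t\,aA_0+(3-t)\,bB_0$ with $1\le t\le2$. These results rest on the Bogomolov inequality and on moduli of sheaves on surfaces. In higher dimension some obstructions are known \cite{Mon}, but to our knowledge there is no classification. We show that the segment $1\le t\le 2$ is the first member of a family of polytopes which govern the problem in every dimension.

\subsection*{Slopes of Ulrich bundles}

Let $(A,H)$ be a polarized abelian variety of dimension $g$. A class $x\in\NS(A)_\R$ is a Hermitian form on $T_0A$. Using $H$, we regard it as a self-adjoint operator, so that $H$ becomes the identity. We write $\lambda(x)=(\lambda_1\le\dots\le\lambda_g)$ for its eigenvalues. The \emph{slope} of a bundle is $\mu(E)=c_1(E)/\rk E$.

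\begin{Def}
The \emph{permutohedron} $\Pi_g\subset\R^g$ is the convex hull of the permutations of $(1,\dots,g)$. By Rado's theorem \cite{MOA}, an increasing vector $\lambda$ lies in $\Pi_g$ if and only if
\[
\lambda_1+\dots+\lambda_k\ge 1+\dots+k\quad(1\le k\le g),\qquad\text{with equality for }k=g.
\]
\end{Def}

We say that an abelian variety $B$ has \emph{real multiplication} if $\End(B)_\Q$ contains a totally real field of degree $\dim B$. Our main result is the following.

\begin{Thm}\label{main}
Let $(A,H)$ be a polarized abelian variety of dimension $g$.
\begin{itemize}
\item[$1)$] Every Ulrich bundle $E$ on $(A,H)$ satisfies $\lambda(\mu(E))\in\Pi_g$.
\item[$2)$] Let $\mu\in\NS(A)_\Q$ satisfy $\lambda(\mu)\in\Pi_g$. Then $\mu$ is the slope of an Ulrich bundle in each of the following cases:
\begin{itemize}
\item[$(a)$] every irrational eigenvalue of $\mu$ is simple;
\item[$(b)$] every simple isogeny factor of $A$ has Picard number one or real multiplication.
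\end{itemize}
\end{itemize}
\end{Thm}

Under $(b)$ the theorem determines all slopes of Ulrich bundles. This covers all abelian varieties of dimension at most $3$, all those of CM type, and all those whose simple factors have dimension $1$ or a prime (Remark \ref{rm}).

The Bogomolov inequality gives only $\sum\lambda_i^2\le\sum i^2$, the ball circumscribed about $\Pi_g$. This agrees with $\Pi_g$ only for $g\le2$. For instance, $(\frac75,\frac75,\frac{18}5,\frac{18}5)$ satisfies the Bogomolov inequality and has all entries in $[1,4]$, but it is excluded by Theorem \ref{main}.

A \emph{hyperelliptic variety} is a quotient of an abelian variety by a finite group acting freely and not only by translations. In dimension two these are the bielliptic surfaces.

\begin{Cor}\label{hyp}
Let $\pi:A\to X$ present a hyperelliptic variety of dimension $g$, let $H$ be ample on $X$ and let $\mu\in\NS(X)_\Q$. Assume $(a)$ or $(b)$ for $(A,\pi^*H,\pi^*\mu)$; this is automatic for $g\le4$. Then $X$ carries an Ulrich bundle of slope $\mu$ whose pullback to $A$ is also Ulrich if and only if $\lambda(\pi^*\mu)\in\Pi_g$.
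\end{Cor}

\subsection*{Chern characters}

Theorem \ref{main} comes from a finer invariant.

\begin{Def}
A \emph{nef decomposition} of $H$ is a tuple $(P_1,\dots,P_g)$ of nef classes with $\sum_jP_j=H$ and $\tr P_j=1$ for all $j$.
\end{Def}

We attach a rational nef decomposition to every Ulrich bundle $E$, in such a way that $\mu(E)=\sum_j jP_j$. If the $P_j$ commute, their eigenvalues in a common eigenbasis form a doubly stochastic matrix. Thus the permutohedron appears for the same reason as in the Schur--Horn theorem. In dimension three the decomposition determines the whole Chern character.

\begin{Thm}\label{main2}
Let $(A,H)$ be a polarized abelian threefold. Assume that its isogeny decomposition contains no repeated elliptic curve and no simple surface with quaternionic multiplication. A rational Hodge class $(r,c_1,\gamma,\chi)$ with $r>0$ has a positive multiple which is the Chern character of an Ulrich bundle if and only if there is a rational nef decomposition $(P_1,P_2,P_3)$ such that
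\[
c_1=r(P_1+2P_2+3P_3),\qquad \gamma\cdot x=\frac{rH^3}{6}\tr\big((6P_1+3P_2+2P_3)x\big),\qquad \chi=rH^3
\]
for all $x\in\NS(A)$. The condition is necessary on every abelian threefold.
\end{Thm}

Necessity is proved in Section 3 using Boij--S\"oderberg theory. In Section 4 we construct bundles as kernels of general matrices and prove that their twists are acyclic by means of King's criterion for quiver representations. Section 5 concludes by convexity.

Two questions are left open. We do not control the ranks of our bundles. We also do not know whether part $2)$ of Theorem \ref{main} holds without $(a)$ or $(b)$; the first undecided cases are certain simple fourfolds of Picard number greater than one.

All varieties are defined over $\mathbb{C}$.

\section{Background material}

\subsection*{Abelian varieties}

We use the following facts from \cite{BL,Mum}. The space $\NS(A)_\Q$ consists of the elements of $\End(A)_\Q$ fixed by the Rosati involution $\dagger$, which is the adjoint on $T_0A$. In particular, $\NS(A)_\R$ contains the spectral projectors of each of its elements. A class is nef (resp.\ ample) when it is positive semidefinite (resp.\ definite), and
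\[
x^g/g!=\chi(H)\det x .
\]
Hence a rational class has a rational characteristic polynomial.

A non-degenerate line bundle $M$ has a single non-zero cohomology group, whose degree is the number of negative eigenvalues. The theta group of $M$ acts irreducibly on it. This group lies over the finite group $K(M)=\{a\in A:t_a^*M\cong M\}$.

A commutative subalgebra $\mathfrak a\subset\End(A)_\Q$ contained in $\NS(A)_\Q$ is a product of totally real fields $K_i$. Its idempotents give an isogeny $\prod A_i\to A$ along which $H$ and all classes of $\mathfrak a$ become exterior sums. Each real embedding of $K_i$ occurs in $T_0A_i$ with multiplicity $\dim A_i/[K_i:\Q]$.

\begin{Def}
The algebra $\mathfrak a$ is \emph{admissible} if $[K_i:\Q]\in\{1,\dim A_i\}$ for every $i$.
\end{Def}

Condition $(a)$ says exactly that $\Q[\mu]$ is admissible.

\begin{Rem}\label{rm}
Let $B$ be simple. If $\dim B$ is prime and $x\in\NS(B)_\Q$ is not a scalar, then $\Q[x]$ is a totally real field of degree $\dim B$. So $B$ has Picard number one or real multiplication.

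If $B$ has real multiplication, then for \emph{any} polarization $H$ the space $\NS(B)_\Q$ contains a field of degree $\dim B$. Indeed, let $K$ be the given field. The forms $\operatorname{Tr}_{K/\Q}(c\det)$, $c\in K$, on the $K$-plane $H_1(B,\Q)$ are of type $(1,1)$, and suitable signs of $c$ give a polarization $H'$ for which $K$ is self-adjoint. Write $H=a^*H'$ with $a\in\End(B)_\R^\times$. Applying $a^*$ to a generator of $K$ gives a real class with distinct eigenvalues relative to $H$. A nearby rational class generates the required field.
\end{Rem}

\subsection*{Bundles of type $\rho$}

We use rational twists as in Jiang--Pareschi \cite{JP}. Let $E$ be a bundle on $A$ and $x\in\NS(A)_\Q$. Choose $N$ with $N^2x$ integral. We write $H^i(E\langle x\rangle)=0$ if $H^i([N]^*E\otimes M)=0$ for a general line bundle $M$ of class $N^2x$. By semicontinuity it is enough to find one such $M$. The condition does not depend on $N$, because the direct image of $\OO$ under an isogeny is a sum of line bundles in $\Pic^0$.

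\begin{Def}
Let $\rho=(\rho_1<\dots<\rho_g)$ be integers. A non-zero bundle $E$ has \emph{type} $\rho$ if $H^\bullet(E\langle-\rho_jH\rangle)=0$ for all $j$.
\end{Def}

An Ulrich bundle has type $(1,\dots,g)$. Conversely, a bundle of this type becomes Ulrich after a general twist by $\Pic^0(A)$.

Let $\varphi:A'\to A$ be an isogeny and polarize $A'$ by $\varphi^*H$. Then $\varphi^*$ and $\varphi_*$ preserve the type. They also preserve $\ch/\rk$, once the rational cohomology rings are identified by $\varphi^*$. We may therefore replace $(A,H)$ by $(A',\varphi^*H)$ at any time.

We put $\rho_0=-\infty$ and $\rho_{g+1}=+\infty$, and denote by $\Pi_\rho$ the convex hull of the permutations of $\rho$. It is described by the inequalities $\sum_{i\le k}\lambda_i\ge\sum_{i\le k}\rho_i$, with equality for $k=g$.

\begin{Lem}\label{bs}
Let $V$ be a bundle on $\PP^g$ such that $V(-n_j)$ is acyclic for integers $n_1<\dots<n_g$. If $n_j<n<n_{j+1}$, then $H^i(V(-n))=0$ for $i\ne j$. Here $n_0=-\infty$ and $n_{g+1}=+\infty$.
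\end{Lem}

\begin{proof}
By \cite[Thm.\ 0.5]{ES}, the cohomology table of $V$ is a positive combination of tables of supernatural bundles. Each of these tables vanishes at the twists $-n_j$, so its $g$ roots are exactly these integers. A supernatural table with these roots has the stated shape \cite[\S6]{ES}.
\end{proof}

\subsection*{General matrices}

Consider vector spaces $V_1,\dots,V_n$ and finitely many spaces $W_l$, together with subspaces $S_{kl}\subset\Hom(V_k,W_l)$ and rational weights $b_l\ge0$. We call these data \emph{semistable} if $\sum_k\dim V_k=\sum_lb_l\dim W_l$ and
\begin{equation}\label{king}
\sum_k\dim U_k\le\sum_lb_l\dim\Big(\sum_kS_{kl}U_k\Big)\qquad\text{for all subspaces }U_k\subset V_k .
\end{equation}

\begin{Thm}[{\cite{Kin,DW,DZ}}]\label{quiver}
If the data are semistable and $a$ is sufficiently divisible, then a general block matrix $\bigoplus_kV_k^{\oplus a}\to\bigoplus_lW_l^{\oplus ab_l}$ with blocks in the $S_{kl}$ is invertible.
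\end{Thm}

Indeed, King's criterion provides a semi-invariant of the corresponding weight which does not vanish on the given representation. By \cite{DW,DZ}, such semi-invariants are spanned by determinants of block matrices.

\begin{Lem}\label{kernel}
Let $p:Y\to A$ be finite and flat. Let $M_1,\dots,M_n$ and $N_l$ be line bundles on $Y$ with all $N_l\otimes M_k^{-1}$ globally generated, and let $\sum_lb_l=n/2$. Assume that for each $j$:
\begin{itemize}
\item[$1)$] the bundles $M_k(-\rho_jp^*H)$ and $N_l(-\rho_jp^*H)$ have cohomology only in degree $j-1$;
\item[$2)$] their cohomology groups, with the maps induced by $\Hom(M_k,N_l)$, form semistable data.
\end{itemize}
Then there is a bundle of type $\rho$ whose Chern character is a multiple of $\sum_k\ch(p_*M_k)-\sum_lb_l\ch(p_*N_l)$.
\end{Lem}

\begin{proof}
Take $a$ large and divisible. A general map $\bigoplus M_k^{\oplus a}\to\bigoplus N_l^{\oplus ab_l}$ drops rank in codimension $an/2+1>g$, so it is surjective. By Theorem \ref{quiver} it induces an isomorphism on cohomology after each of the $g$ twists. The direct image of its kernel is the required bundle.
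\end{proof}

\section{The nef decomposition of an Ulrich bundle}

We first show that a bundle of type $\rho$ has at most one non-zero cohomology group for a whole open set of twists. The case $j=0$ is related to the generic vanishing questions of Mustopa \cite{Mus}.

\begin{Prop}\label{natural}
Let $E$ have type $\rho$ and let $0\le j\le g$. If all eigenvalues of $x\in\NS(A)_\Q$ lie in $(\rho_j,\rho_{j+1})$, then $H^i(E\langle-x\rangle)=0$ for $i\ne j$.
\end{Prop}

\begin{proof}
Let $L=\OO_A(3H)$, which is very ample, and let $f:A\to\PP^g$ be finite with $f^*\OO(1)=L$.

Suppose first that $x=tH$. Choose $N$ such that $n=N^2/3$ and $nt$ are integers. For general $\alpha\in\Pic^0(A)$, the bundle $V=f_*([N]^*E\otimes\alpha)$ has acyclic twists $V(-n\rho_k)$. So Lemma \ref{bs} gives the claim.

In general, choose a rational $t<\rho_{j+1}$ larger than all eigenvalues of $x$. For $N$ large and divisible, a line bundle $M$ in the ample class $N^2(tH-x)$ is $0$-regular with respect to $L$. The kernel of the evaluation map of a $0$-regular sheaf is $(g+1)$-regular, by the long exact sequence. Iterating as in \cite{Ara}, we obtain a left resolution of $M$ whose $k$-th term is a sum of copies of $L^{-k(g+1)}$.

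Let $F=[N]^*E\otimes M_0$, with $M_0$ general of class $-N^2tH$. If $N$ is so large that $t+3g(g+1)/N^2<\rho_{j+1}$, the first case shows that $F\otimes L^{-k(g+1)}$ has no cohomology in degrees $>j$ for $0\le k\le g$. The resolution then gives $H^i(F\otimes M)=0$ for $i>j$.

The dual $E^*$ has type $(-\rho_g,\dots,-\rho_1)$. Applying the above to $E^*$ and using Serre duality gives the vanishing for $i<j$.
\end{proof}

The form $\tr(xy)$ is rational and positive definite on $\NS(A)_\Q$. For $E$ of type $\rho$ and rank $r$, we can therefore define $P_j=P_j(E)\in\NS(A)_\Q$ by
\begin{equation}\label{defP}
\ch_{g-1}\big(E(-\rho_jH)\big)\cdot x=r\chi(H)\prod_{i\ne j}(\rho_i-\rho_j)\,\tr(P_jx)\qquad\text{for all }x\in\NS(A)_\Q .
\end{equation}

\begin{Thm}\label{nec}
The tuple $(P_1,\dots,P_g)$ is a nef decomposition of $H$, and $\mu(E)=\sum_j\rho_jP_j$. In particular $\lambda(\mu(E))\in\Pi_\rho$.
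\end{Thm}

\begin{proof}
Put $\mu=\mu(E)$ and $\chi_E(y)=\frac1{r\chi(H)}\int_A\ch(E)e^{-y}$. The polynomial $\chi_E(tH)$ has leading term $(-t)^g$ and vanishes at the $\rho_i$. Hence $\chi_E(tH)=\prod_i(\rho_i-t)$, and $\tr\mu=\sum_i\rho_i$.

The derivative $D_x(t)=\frac{d}{d\varepsilon}\chi_E(tH-\varepsilon x)|_{\varepsilon=0}$ is a polynomial in $t$ of degree at most $g-1$. By \eqref{defP} and Lagrange interpolation,
\begin{equation}\label{lagrange}
D_x(t)=\sum_j\tr(P_jx)\prod_{i\ne j}(\rho_i-t).
\end{equation}
Taking $x=H$ gives $\tr P_j=1$.

The coefficients of $t^{g-1}$ and $t^{g-2}$ in $D_x$ depend only on $\mu$ and $x$. They can thus be computed with $e^\mu$ in place of $\ch(E)/r$, in which case $D_x(t)$ equals
\[
\tr\big(x\adj(\mu-t)\big)=\tr(x)(-t)^{g-1}+\big(\tr\mu\tr x-\tr(\mu x)\big)(-t)^{g-2}+\cdots .
\]
Comparing with \eqref{lagrange} gives $\sum P_j=H$ and $\sum\rho_jP_j=\mu$.

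Let $x$ be ample. For small rational $\varepsilon>0$ the eigenvalues of $\rho_jH-\varepsilon x$ lie in $(\rho_{j-1},\rho_j)$. Proposition \ref{natural} gives $(-1)^{j-1}\chi_E(\rho_jH-\varepsilon x)\ge0$, and so $(-1)^{j-1}D_x(\rho_j)\ge0$. This means $\tr(P_jx)\ge0$. By continuity the same holds for all real nef $x$. Taking for $x$ the spectral projectors of $P_j$, we see that $P_j$ is nef.

Finally, let $Q$ be the orthogonal projector of $T_0A$ onto the span of the first $k$ vectors of an ordered orthonormal eigenbasis of $\mu$. The numbers $\tr(P_jQ)$ lie in $[0,1]$ and add up to $k$. Therefore
\[
\lambda_1+\dots+\lambda_k=\sum_j\rho_j\tr(P_jQ)\ge\rho_1+\dots+\rho_k.\qedhere
\]
\end{proof}

\section{Construction of bundles of type $\rho$}

We give one construction for each of the two kinds of factors of an admissible algebra. Both start from the map
\[
\Psi:\R^g\to\R^g,\qquad\Psi(x)=\Big(\prod_i(x_i-\rho_j)\Big)_{1\le j\le g}.
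\]

\begin{Lem}\label{interlace}
Let $v\in\R^g$ satisfy $\rho_i<v_i<\rho_{i+1}$ for all $i$. Then $\Psi$ is a local diffeomorphism at $v$, and there is $u\in\R^g$ with $\rho_i<u_i<v_i$ and $2\Psi(u)=\Psi(v)$.
\end{Lem}

\begin{proof}
Near a monic polynomial of degree $g$ with distinct real roots, both the roots and the values at $\rho_1,\dots,\rho_g$ are systems of coordinates. This gives the first claim. The monic polynomial $\frac12\prod(t-\rho_i)+\frac12\prod(t-v_i)$ changes sign on each interval $(\rho_i,v_i)$. Let $u_i$ be its root there.
\end{proof}

\subsection*{Real multiplication}

In this case there are line bundles of every index, a feature also used in \cite{Gri}.

\begin{Prop}\label{real}
Let $K\subset\NS(A)_\Q$ be a field of degree $g$, and let $e_1,\dots,e_g$ be the minimal idempotents of $K\otimes\R$ in any order. There are bundles $E$ of type $\rho$ with $P_j(E)\in K$ and $(P_1(E),\dots,P_g(E))$ arbitrarily close to $(e_1,\dots,e_g)$.
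\end{Prop}

\begin{proof}
Identify $K\otimes\R$ with $\R^g$ by the $e_i$. Then $K$ is dense and $\Psi(K)\subset\Q^g$. Take $u,v$ as in Lemma \ref{interlace}, with $v$ close to $\rho$. Choose $v^0,\dots,v^g\in K$ near $v$ such that $\Psi(v)$ is interior to the convex hull of the $\Psi(v^l)$. After replacing $u$ by a nearby element of $K$, we have
\begin{equation}\label{balance}
\Psi(u)=\sum_lb_l\Psi(v^l),\qquad b_l\in\Q_{>0},\qquad\sum_lb_l=\tfrac12 .
\end{equation}
The classes $v^l-u$ are ample. After pulling back by a multiplication map, we may assume that $u$ and $v^l$ are the classes of line bundles $M$ and $N_l$, and that each $v^l-u$ is twice an integral class.

The bundles $M(-\rho_jH)$ and $N_l(-\rho_jH)$ are non-degenerate of index $j-1$. Choose $\nu$ such that $A[\nu]$ contains all their groups $K(\cdot)$, and put $\Gamma=\Pic^0(A)[\nu]$. We apply Lemma \ref{kernel} on $Y=A$, with sources $M\otimes\beta$ and targets $N_l\otimes\beta$ for $\beta\in\Gamma$. The target $N_l\otimes\beta$ has weight $b_l$. Fix $j$, and call the cohomology groups of the twisted bundles $V_\beta$ and $W_{l,\beta}$. The equality of dimensions is \eqref{balance}, so it remains to prove \eqref{king}.

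We may assume that every space of maps $V_\beta\to W_{l,\beta'}$ is non-zero. Indeed, there is a non-zero morphism between the two line bundles. Since the Fourier--Mukai transform is an equivalence \cite{Muk}, it induces a non-zero morphism between their transforms, which are vector bundles in the same degree. It is therefore non-zero on cohomology after a general twist $\alpha\in\Pic^0(A)$. We twist $M$ and all $N_l$ by one such $\alpha$, chosen to work for all $j,l,\beta,\beta'$.

Define the \emph{defect} of a family $(U_\beta)$ to be the left side of \eqref{king} minus the right side. It is a supermodular function, so there is a unique largest family of maximal defect. Translation by a point of $A[\nu]$ permutes the isomorphism classes of the twisted sources, and those of the twisted targets for each $l$. It is compatible with the spaces of maps. Hence it preserves this largest family and the family of its images.

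In particular each $U_\beta$, and each image in $W_{l,\beta}$, is stable under the corresponding theta group. Each is thus zero or the whole space. As all spaces of maps are non-zero, either every $U_\beta$ vanishes or every image is the whole target. In both cases the defect is at most $0$, which proves \eqref{king}.

We obtain $E$ of type $\rho$ with
\[
\ch(E)/\rk E=2e^u-2\sum_lb_le^{v^l}.
\]
By \eqref{defP}, $P_j(E)$ is a rational combination of $\adj(u-\rho_j)$ and the $\adj(v^l-\rho_j)$, so it lies in $K$. As $u$ and the $v^l$ tend to $\sum\rho_ie_i$, it tends to $e_j$.
\end{proof}

\subsection*{Arbitrary abelian varieties}

\begin{Prop}\label{scalar}
Every polarized abelian variety carries a bundle $E$ of type $\rho$ whose Chern character is a polynomial in $H$. For such a bundle $P_j(E)=H/g$ for all $j$.
\end{Prop}

For $g=1$ one takes a line bundle of class $\rho_1H$, so assume $g\ge2$. Line bundles of intermediate index may not exist on $A$, and we find them on a finite cover instead. The cover comes from the construction of supernatural bundles in \cite[\S6]{ES}. Pulling that construction back is known to give lim Ulrich sequences \cite{IMW} and weakly Ulrich bundles \cite{Pin}. Exact vanishing will follow from Lemma \ref{expansion}.

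Let $L$ and $f:A\to\PP^g$ be as in the proof of Proposition \ref{natural}, and let $e=\deg f$. Let $q:(\PP^1)^g\to\operatorname{Sym}^g\PP^1=\PP^g$ be the quotient map, so that $q^*\OO(1)=\OO(\mathbf 1)$ with $\mathbf 1=(1,\dots,1)$. Put
\[
Y=A\times_{\PP^g}(\PP^1)^g,\qquad p:Y\to A,\qquad h:Y\to(\PP^1)^g .
\]
Both projections are finite and flat. The map $q$ sends $\{0\}^{g-1}\times\PP^1$ isomorphically onto a line $\ell$. After composing $f$ with a general automorphism, $C=f^{-1}(\ell)$ is a smooth irreducible curve. We identify it with $h^{-1}(\{0\}^{g-1}\times\PP^1)$.

Fix a non-trivial $\alpha\in\Pic^0(A)$, and for $w\in\Z^g$ put $\mathscr M(w)=p^*\alpha\otimes h^*\OO(w)$. No twist $\alpha\otimes L^t$ has intermediate cohomology, so $f_*\alpha=\bigoplus_{s=1}^e\OO(-k_s)$ by Horrocks' criterion. Thus
\begin{equation}\label{split}
h_*\mathscr M(w)=\bigoplus_{s=1}^e\OO(w-k_s\mathbf 1).
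\end{equation}

The \emph{density} of a subset of a finite set, or of a subspace of a vector space, is the ratio of the cardinalities, or of the dimensions.

\begin{Lem}\label{expansion}
Fix $0\le j<g$ and $\omega,\omega'\in\R^g$ with $\omega_i<\omega'_i<0$ for $i\le j$ and $0<\omega_i<\omega_i'$ for $i>j$. Let $w=m\omega+O(\sqrt m)$ and $w'=m\omega'+O(\sqrt m)$ be integer vectors, and put $S=\Hom(\mathscr M(w),\mathscr M(w'))$. For $m\gg0$ and every subspace $U\subset H^j(Y,\mathscr M(w))$, the density of $SU\subset H^j(Y,\mathscr M(w'))$ is at least that of $U$.
\end{Lem}

We need a combinatorial fact. A \emph{$\kappa$-pair} consists of the integer intervals $[0,a]$ and $[0,a+d]$, taken in either order and up to translation, where $d\ge\kappa(a+d+1)$. Points $y\in[0,a]$ and $y'\in[0,a+d]$ are \emph{adjacent} if $0\le y'-y\le d$.

\begin{Lem}\label{boxes}
Let $(B_i,B_i')$, $1\le i\le n$, be $\kappa$-pairs, and define adjacency between $B=\prod B_i$ and $B'=\prod B_i'$ coordinatewise. If $\Sigma\subset B$ has density $\sigma$, then its set of neighbours $N(\Sigma)\subset B'$ has density $\sigma'\ge\sigma+\frac\kappa n\sigma(1-\sigma)$.
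\end{Lem}

\begin{proof}
Let $n=1$. If $B$ is the shorter interval and $\Sigma\ne\varnothing$, then $|N(\Sigma)|\ge|\Sigma|+d$, so $\sigma'\ge\sigma+\kappa(1-\sigma)$. If $B$ is the longer interval and $N(\Sigma)\ne B'$, apply this to $B'\smallsetminus N(\Sigma)$, whose neighbours avoid $\Sigma$. We get $\sigma\le(1-\kappa)\sigma'$. The claim follows in both cases, and it is clear in the two remaining ones.

For general $n$, let $\tau_i$ be the mean of $\sigma_\Lambda(1-\sigma_\Lambda)$ over the lines $\Lambda\subset B$ in direction $i$, where $\sigma_\Lambda$ is the density of $\Sigma\cap\Lambda$ in $\Lambda$. The Efron--Stein inequality \cite{EfS} for the indicator function of $\Sigma$ says that $\sigma(1-\sigma)\le\sum_i\tau_i$. Now $N(\Sigma)$ is obtained by taking neighbours one coordinate at a time, in any order. Begin with a coordinate maximizing $\tau_i$. This step raises the density by at least $\kappa\tau_i$, and the later steps do not lower it.
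\end{proof}

\begin{proof}[Proof of Lemma \ref{expansion}]
Put $\delta=w'-w$, and let $\theta,\theta'$ be the densities of $U$ and $SU$. All implied constants are independent of $m$ and $U$. The pairs of intervals below are $\kappa$-pairs for a fixed $0<\kappa\le\frac12$, which we also choose with $\kappa\le\delta_g/w_g'$.

Let $I(n)=[0,n]$ for $n\ge0$ and $I(n)=[n+1,-1]$ for $n\le-2$. The monomials $z^y$, $y\in I(n)$, form a basis of the cohomology of $\OO_{\PP^1}(n)$. By \eqref{split}, $H^j(\mathscr M(w))$ has a monomial basis indexed by the disjoint union of the boxes $B_s=\prod_iI(w_i-k_s)$. Likewise $w'$ gives boxes $B_s'$. An element of $S$ acts by a matrix of polynomials, after which the monomials outside the $B_s'$ are discarded.

\medskip\noindent\textbf{Case 1: $\theta\le\frac1{3e}$ or $\theta\ge1-\frac1{3e}$.} Order the basis first by $s$ and then lexicographically. The lowest monomials of the elements of $U$ form subsets $\Sigma_s\subset B_s$ of total size $\dim U$. Let $\sigma_s$ be their densities. The monomials $z^d$ with $0\le d_i\le\delta_i$ lie in $S$ and preserve the summands of \eqref{split}. Hence the lowest monomials of $SU$ include every $N(\Sigma_s)$.

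Each box accounts for a proportion $1/e+O(1/m)$ of its basis. If $\theta\le\frac1{3e}$, then all $\sigma_s\le\frac12$, and Lemma \ref{boxes} gives
\[
\theta'\ge\Big(1+\frac\kappa{2g}\Big)\big(1-O(1/m)\big)\theta\ge\theta .
\]
If $\theta\ge1-\frac1{3e}$, then all $\sigma_s\ge\frac12$, and in the same way
\[
1-\theta'\le\Big(1-\frac\kappa{2g}\Big)\big(1+O(1/m)\big)(1-\theta)\le1-\theta .
\]

\noindent\textbf{Case 2: $\frac1{3e}\le\theta\le1-\frac1{3e}$.} Here we use that $C$ is irreducible. Fix $c$ such that $H^0(A,L^c)\to H^0(C,L^c)$ is surjective and $(f|_C)_*L^c$ is globally generated. For $m\gg0$ the restriction
\begin{equation}\label{restrict}
H^0\big(Y,h^*\OO(c,\dots,c,\delta_g)\big)\to H^0(C,L^{\delta_g})
\end{equation}
is surjective, because its image contains $H^0(C,L^c)\cdot H^0(\OO_{\PP^1}(\delta_g-c))$.

Expand cohomology classes in the first $g-1$ variables only, as $\xi=\sum_{y\in\Z^{g-1}}z^y\xi_y$. For $i<g$ consider the intervals $\bigcap_sI(w_i-k_s)$ and $\bigcap_sI(w_i'-k_s)$, and remove from the longer one the $c$ points farthest from $0$. The result is a $\kappa$-pair, with adjacency $0\le y_i'-y_i\le\delta_i-c$. Let $B,B'\subset\Z^{g-1}$ be the products of these intervals.

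For $y\in B$ the coefficient $\xi_y$ ranges over $H^0(C,\alpha\otimes L^{w_g})$, and similarly for $B'$. The exponents outside $B$ and $B'$ account for a proportion $O(1/m)$ of the dimensions.

Let $U_y$ be the space of coefficients $\xi_y$ of those $\xi\in U$ which have no term lexicographically below $y$. For $y\in B$ let $\theta_y$ be its density. Define $U'_{y'}$ and $\theta'_{y'}$ from $SU$ in the same way. Writing $\mathbb E$ for the mean over $B$ or $B'$, we have
\[
\theta=\mathbb E\,\theta_y+O(1/m),\qquad\theta'=\mathbb E\,\theta'_{y'}+O(1/m).
\]

Suppose that $y$ and $y'$ are adjacent. Multiplying by $z^{y'-y}$ times a section from the source of \eqref{restrict} shows that $U'_{y'}\supset H^0(C,L^{\delta_g})\cdot U_y$. If $U_y\ne0$, then Hopf's lemma on bilinear maps without zero divisors \cite[Ch.\ III, \S1]{ACGH} gives
\[
\dim U'_{y'}\ge\dim U_y+h^0(C,L^{\delta_g})-1 .
\]
Put $\phi(t)=t+\kappa t(1-t)$. By Riemann--Roch on $C$, and trivially if $U_y=0$, we obtain $\theta'_{y'}\ge\phi(\theta_y)-O(1/m)$.

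Apply Lemma \ref{boxes} to the level sets $\{y:\phi(\theta_y)>t\}$, of density $\sigma_t$, and integrate over $t$. This gives
\[
\theta'\ge\mathbb E\,\phi(\theta_y)+\frac\kappa g\int_0^1\sigma_t(1-\sigma_t)\,dt-O(1/m).
\]
The integral equals $\frac12\mathbb E|\phi(\theta_y)-\phi(\theta_{\tilde y})|$ for independent $y,\tilde y\in B$. Since $\phi'\ge\frac12$ and $0\le\theta_y\le1$, it is at least $\frac12\operatorname{Var}(\theta_y)$. Moreover
\[
\mathbb E\,\theta_y(1-\theta_y)+\operatorname{Var}(\theta_y)=(\mathbb E\,\theta_y)(1-\mathbb E\,\theta_y).
\]
Hence $\theta'\ge\theta+\frac\kappa{2g}\theta(1-\theta)-O(1/m)$, which exceeds $\theta$ for $m\gg0$.
\end{proof}

\begin{proof}[Proof of Prop.\ \ref{scalar}]
Take $u,v$ as in Lemma \ref{interlace}, and let $\eta_0,\dots,\eta_g\in\R^g$ be the vertices of a simplex with $0$ in its interior. Let $m=3n^2$ with $n\gg0$, and set
\[
\hat u=\lfloor mu\rfloor,\qquad\hat v^l=\lfloor mv+\sqrt m\,\eta_l\rfloor .
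\]
For $w\in\Z^g$, let $X(w)\in\Q^g$ have entries $\chi(\mathscr M(w-m\rho_j\mathbf 1))/(em^g)$. By \eqref{split}, $X(w)=\Psi(w/m)+O(1/m)$ when $w=O(m)$. Therefore
\[
2X(\hat u)=\Psi(v)+O(1/m),\qquad X(\hat v^l)=\Psi(v)+m^{-1/2}\,d\Psi_v(\eta_l)+O(1/m).
\]
As $d\Psi_v$ is invertible, $2X(\hat u)$ lies in the convex hull of the $X(\hat v^l)$. So $X(\hat u)=\sum b_lX(\hat v^l)$ with rational $b_l\ge0$ adding up to $\frac12$.

We apply Lemma \ref{kernel} for the polarization $L^m$, with the single source $\mathscr M(\hat u)$ and the targets $\mathscr M(\hat v^l)$. After twisting by $-m\rho_j\mathbf 1$, the first $j-1$ coordinates are negative and the others positive. By \eqref{split} the cohomology lies in degree $j-1$. The weighted dimensions agree by the choice of the $b_l$. Inequality \eqref{king} then follows from Lemma \ref{expansion}, applied to each target.

We obtain a bundle of type $\rho$ for $L^m$. Its Chern character is a polynomial in $H$, since $p_*\mathscr M(w)=\alpha\otimes f^*q_*\OO(w)$. As $L^m\equiv[3n]^*H$, its direct image under $[3n]$ is the required $E$. By \eqref{defP} each $P_j(E)$ is a multiple of $H$, and its trace is $1$.
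\end{proof}

\section{Ulrich bundles on abelian and hyperelliptic varieties}

Both $\mu(E)$ and $P_j(E)$ depend linearly on $\ch(E)/\rk E$. Taking direct sums, we see that a rational point in the convex hull of finitely many values of these invariants is again such a value.

\begin{Prop}\label{birkhoff}
Let $\mathfrak a\subset\NS(A)_\Q$ be admissible. Every nef decomposition $P=(P_1,\dots,P_g)$ with $P_j\in\mathfrak a$ comes from a bundle of type $\rho$. The slopes of these bundles are dense in $\{x\in\mathfrak a_\R:\lambda(x)\in\Pi_\rho\}$.
\end{Prop}

\begin{proof}
We may assume that $A=\prod A_i$ as a polarized variety, with $\mathfrak a=\prod K_i$. A common eigenbasis identifies $\mathfrak a_\R$ with the vectors of $\R^g$ which are constant on the coordinates of each $A_i$ with $K_i=\Q$. Let $\mathrm{av}:\R^g\to\mathfrak a_\R$ be the projection which averages these coordinates.

The nef decompositions in $\mathfrak a_\R$ form a polytope $\mathscr D$, namely the doubly stochastic matrices whose columns lie in $\mathfrak a_\R$. Let $\Phi$ be the face which has $P$ in its relative interior. A non-zero element of $K_i$ has no zero coordinate on $A_i$. Hence $\Phi$ is defined by requiring, for certain pairs $(i,j)$, that the whole $A_i$-component of the $j$-th column vanishes.

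By Birkhoff's theorem \cite{MOA}, every point of $\Phi$ is a convex combination of permutation matrices $\sigma$ satisfying the same vanishing conditions. It is then also a convex combination of the matrices $\mathrm{av}(\sigma)\in\Phi$, obtained by averaging each column.

Fix such a $\sigma$. It assigns to each $A_i$ a set $J_i$ of $\dim A_i$ columns. If $E_i$ has type $(\rho_j)_{j\in J_i}$ on $A_i$, then $E=\boxtimes_iE_i$ has type $\rho$ by the K\"unneth formula, as in \cite[Prop.\ 2.6]{ESW}. For $j\in J_i$, formula \eqref{defP} shows that $P_j(E)$ is $P_j(E_i)$ extended by zero. Choose $E_i$ by Proposition \ref{scalar} if $K_i=\Q$, and by Proposition \ref{real} otherwise. The decomposition of $E$ then lies in $\Phi$ and can be made arbitrarily close to $\mathrm{av}(\sigma)$.

So the convex hull of the decompositions in $\Phi$ which come from bundles is dense in $\Phi$. It therefore contains the relative interior of $\Phi$, and in particular $P$. This proves the first claim.

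If $x\in\mathfrak a_\R$ and $\lambda(x)\in\Pi_\rho$, then $x=\mathrm{av}(x)$ is a convex combination of averaged permutations of $\rho$. The construction above, applied to all $\sigma$, shows that each of these is a limit of slopes. This proves the second claim.
\end{proof}

\begin{proof}[Proof of Thm.\ \ref{main}]
Part $1)$ is contained in Theorem \ref{nec}. We prove part $2)$ for all types $\rho$ at once, by induction on $g$. Let $\lambda=\lambda(\mu)\in\Pi_\rho$.

Suppose first that $\sum_{i\le k}\lambda_i=\sum_{i\le k}\rho_i$ for some $0<k<g$. The inequalities for $k-1$ and $k+1$ give $\lambda_k\le\rho_k<\rho_{k+1}\le\lambda_{k+1}$. Hence no other choice of $k$ eigenvalues has this sum. The sum is rational, so the multiset $\{\lambda_1,\dots,\lambda_k\}$ is Galois stable, and the corresponding spectral projector lies in $\Q[\mu]$. Up to isogeny, $(A,H,\mu)$ is then a product of two triples. Both satisfy the same hypothesis $(a)$ or $(b)$, and their eigenvalues lie in the permutohedra of $(\rho_1,\dots,\rho_k)$ and $(\rho_{k+1},\dots,\rho_g)$. The exterior product of the two bundles given by induction has type $\rho$ and slope $\mu$.

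Suppose now that all inequalities with $0<k<g$ are strict. Put $\mathscr V=\Q[\mu]\otimes\R$ in case $(a)$ and $\mathscr V=\NS(A)_\R$ in case $(b)$. Then $\mu$ is an interior point of
\[
\mathscr P=\{x\in\mathscr V:\lambda(x)\in\Pi_\rho\}
\]
inside the hyperplane $\tr x=\sum\rho_i$ of $\mathscr V$. It suffices to show that slopes of bundles of type $\rho$ are dense in $\mathscr P$, for then $\mu$ is a convex combination of finitely many of them. In case $(a)$ this is Proposition \ref{birkhoff}.

In case $(b)$, write $A$ up to isogeny as a polarized product of simple varieties $A_i$. Let $K_i=\Q$ if $A_i$ has Picard number one. Otherwise let $K_i\subset\NS(A_i)_\Q$ be a field of degree $\dim A_i$, which exists by Remark \ref{rm}. Then $\mathfrak a=\prod K_i$ is admissible, and every element of $\NS(A)_\R$ commuting with $\mathfrak a$ lies in $\mathfrak a_\R$.

Let $\mathscr U$ be the identity component of the compact group $\{u\in\End(A)_\R:u^\dagger u=1\}$. Its rational points are dense: the Cayley transform gives density near the identity, and the closure of a subgroup is a subgroup. Rational points of $\mathscr U$ preserve the set of slopes. Indeed, if $Nu\in\End(A)$, then $(Nu)^*H\equiv[N]^*H$. So $[N]_*(Nu)^*E$ has type $\rho$ whenever $E$ does, and its slope is $u^\dagger\mu(E)u$.

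By Proposition \ref{birkhoff}, it remains to check that every $x\in\NS(A)_\R$ is $\mathscr U$-conjugate to an element of $\mathfrak a_\R$. Let $a$ generate the algebra $\mathfrak a_\R$, and let $y$ maximize $\tr(ay)$ on the orbit of $x$. Differentiating gives $\tr([a,y]\zeta)=0$ for every $\zeta\in\End(A)_\R$ with $\zeta^\dagger=-\zeta$. Taking $\zeta=[a,y]$ yields $[a,y]=0$, so $y\in\mathfrak a_\R$.
\end{proof}

\begin{proof}[Proof of Thm.\ \ref{main2}]
Let $E$ be Ulrich of rank $r$. Theorem \ref{nec} gives $c_1(E)$. Formula \eqref{lagrange} at $t=0$ gives $\ch_2(E)\cdot x$, and $\chi(E)=6r\chi(H)=rH^3$. This proves necessity on any abelian threefold.

For the converse, the hypothesis says that the simple factors of $A$ are pairwise non-isogenous. By Albert's classification \cite[Ch.\ 5]{BL} and Remark \ref{rm}, the rational N\'eron--Severi group of each factor is $\Q$ or a field of degree equal to its dimension. So $\NS(A)_\Q$ is itself an admissible algebra, and Proposition \ref{birkhoff} realizes every rational nef decomposition by an Ulrich bundle. A Hodge class in $H^4(A,\Q)$ is determined by its intersection numbers with divisors. Hence the Chern character of this bundle is a positive multiple of the given class.
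\end{proof}

\begin{proof}[Proof of Cor.\ \ref{hyp}]
Write $X=A/G$. Necessity follows from Theorem \ref{main} applied to the pullback. Conversely, let $F$ be Ulrich on $(A,\pi^*H)$ with slope $\pi^*\mu$. Then $\pi_*F$ is Ulrich by the projection formula. Its pullback $\bigoplus_{\gamma\in G}\gamma^*F$ is Ulrich of slope $\pi^*\mu$, so $\pi_*F$ has slope $\mu$.

Finally, take an element of $G$ which is not a translation. Its linear part has the eigenvalue $1$, since the element has no fixed point. Hence $A$ is not simple. For $g\le4$ its simple factors have dimension at most $3$, so $(b)$ holds by Remark \ref{rm}.
\end{proof}

\end{document}
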